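\documentclass[reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Bounds for spherical averages on fractal measures\\ and the Mattila--Sj\"olin theorem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\eps>0$ and all sufficiently large $d$, the distance set of a Borel set in $\R^d$ of Hausdorff dimension greater than $d/2+\eps$ contains an interval. The previous threshold was $(d+1)/2$, due to Mattila and Sj\"olin, and no threshold below $d/2$ is possible. The theorem follows from $L^2$ bounds for spherical averages relative to Frostman measures. We also bound the linear and bilinear spherical maximal functions relative to such measures, with thresholds that are sharp up to $\eps$. The proof combines additive combinatorics, the sum-product theorem and fast matrix multiplication.
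\end{abstract}

\noindent\textbf{Keywords.} Distance set, spherical average, bilinear maximal function, Frostman measure, approximate group

\section{Introduction and main results}

Call a Borel measure $\mu$ on the unit ball of $\R^d$ \emph{$s$-Frostman} if its mass is at most $1$ and $\mu(B(x,\rho))\le\rho^s$ for all $x$ and $\rho>0$. The linear and bilinear spherical averages relative to $\mu$, with radius $t\ge0$ and thickness $h>0$, are
\begin{align*}
A_{t,h}f(x)&=\frac1h\int_{t\le|x-y|<t+h}f(y)\,d\mu(y),\\
\mathcal A_{t,h}(f,g)(x)&=\frac1h\iint_{t\le|(x-y,\,x-z)|<t+h}f(y)g(z)\,d\mu(y)\,d\mu(z).
\end{align*}
For Lebesgue measure these are thickened forms of the averages studied by Stein \cite{Ste}, Jeong and Lee \cite{JL}, and Borges and Foster \cite{BF}. The last authors bound the lacunary bilinear spherical maximal function by using the $L^2$ decay of frequency localized linear averages. They also recall the connection between multilinear averages and Falconer type problems.

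In those problems the measure is fractal. The same $L^2$ decay gains $(d-1)/2$ derivatives, while an $s$-Frostman measure loses $d-s$. Hence $A_{t,h}$ is bounded on $L^2(\mu)$ when $s>(d+1)/2$; see \cite{IKSTU}. This computation underlies two classical theorems about the distance set
$$\Delta(E)=\{|x-y|:x,y\in E\}.$$
Falconer \cite{Fal} showed that $\Delta(E)$ has positive measure if $\dim_HE>(d+1)/2$, and that it can be null if $\dim_HE<d/2$. Mattila and Sj\"olin \cite{MS} showed that it contains an interval if $\dim_HE>(d+1)/2$.

The threshold for positive measure was lowered many times, and OpenAI \cite{OAI} recently reached the conjectured value $d/2$; see also \cite{BIY}. To our knowledge the threshold for an interval has not been lowered in any dimension. One obstacle is that an interval requires control of every distance, and not just of almost every distance. Another is that the bound for $A_{t,h}$ fails below $(d+1)/2$ when $d=2,3$. For suitable curved norms it fails below $(d+1)/2$ in every dimension \cite{IS}. Related examples and estimates appear in \cite{OO}.

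We show that, for the Euclidean norm, the gap between $d/2$ and $(d+1)/2$ closes as $d\to\infty$.

\begin{thm}[Intervals in distance sets]\label{distances}
For every $\eps>0$ there is $d_0$ such that the following holds for $d\ge d_0$ and every Borel set $E\subset\R^d$.
\begin{enumerate}
\item[(a)] If $\dim_HE>\frac d2+\eps$, then $\Delta(E)$ contains an interval.
\item[(b)] If $\dim_HE>\frac{d+1}2+\eps$, then $\{|x-y|:y\in E\}$ contains an interval for some $x\in E$.
\end{enumerate}
\end{thm}

For (b), Peres and Schlag \cite{PS} obtained the threshold $(d+2)/2$. Liu's identity \cite{Liu} and the estimate of Du and Zhang \cite{DZ} give $d(d+1)/(2d-1)$, which is about $d/2+3/4$; see also \cite{BFOP}.

\begin{thm}[Bounds for averages and maximal functions]\label{operators}
For every $\eps>0$ there is $d_0$ such that the following holds for $d\ge d_0$ and every $s$-Frostman measure $\mu$, with constants depending only on $d,s,\eps$.
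\begin{enumerate}
\item[(a)] If $s>\frac d2+\eps$, then $\sup_{t,h}\|A_{t,h}f\|_{L^2(\mu)}\lesssim\|f\|_{L^2(\mu)}$. Moreover, the image of $\mu\times\mu$ under $(x,y)\mapsto|x-y|^2$ has a continuous density.
\item[(b)] If $s>\frac{d+1}2+\eps$, then $\big\|\sup_{t,h}|A_{t,h}f|\big\|_{L^2(\mu)}\lesssim\|f\|_{L^2(\mu)}$.
\item[(c)] If $s>\frac d2+\eps$, then $\big\|\sup_{t,h}|\mathcal A_{t,h}(f,g)|\big\|_{L^1(\mu)}\lesssim\|f\|_{L^2(\mu)}\|g\|_{L^2(\mu)}$.
\end{enumerate}
\end{thm}

\begin{rem}[Sharpness]
Falconer's lattice examples have any dimension below $d/2$. Their squared distances form a null set, and so do the sums of two squared distances. Thus Theorem \ref{distances}(a) and Theorem \ref{operators}(a),(c) fail below $d/2$.

For Theorem \ref{operators}(b), let $d/2\le s<(d+1)/2$ and $k=\lfloor d/2\rfloor$. Take the sphere of radius $1/2$ in $\R^{k+1}\times\{0\}$ and the ball of radius $1/2$ in $\{0\}\times\R^{d-k-1}$. Spread masses $c\delta^{s-k}$ and $c\delta^{s-d+k+1}$ uniformly over their $\delta$-neighborhoods. The resulting measure is $s$-Frostman. Testing on the indicator of the first neighborhood shows that the maximal operator has norm $\gtrsim\delta^{s-(d+1)/2}$.
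\end{rem}

\begin{rem}
We do not remove $\eps$, we do not compute $d_0$, and we obtain nothing in low dimensions. The result of \cite{OAI} is not used.
\end{rem}

Both theorems come from an estimate for the Schr\"odinger propagators. Write $e(t)=e^{2\pi it}$ and
$$U_rf(x)=(2r)^{d/2}\int_{\R^d}e(r|x-y|^2)f(y)\,dy,\qquad r>0.$$
Up to a dilation and two unimodular factors, $U_r$ is the Fourier transform, so it is unitary on $L^2(\R^d)$.

Let $R$ be a large parameter. A set $E$ is \emph{$C$-thin} if
$$|E|\le R^{C-d/2}\quad\text{and}\quad|E\cap B(x,\rho)|\le R^{C-d/2}\rho^{d/2}\ \text{ for all }x\text{ and }\rho>0.$$
It is \emph{cubical} if it is a finite union of half-open cubes of one grid, of any mesh.

\begin{thm}[Almost orthogonality on thin sets]\label{main}
For all $\eps>0$ and $C\ge1$ there is $d_0$ such that the following holds for $d\ge d_0$ and large $R$. Let $E\subset B(0,2)$ be cubical and $C$-thin, let $f\in L^2$ be supported in $E$, and let $a$ be measurable with $|a|\le1$. Then
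\begin{equation}\label{mainbounds}
\int_R^{2R}\|U_rf\|_{L^2(E)}^2\,dr\le R^\eps\|f\|_2^2,
\qquad
\Big\|\int_R^{2R}a(r)U_rf\,dr\Big\|_{L^2(E)}\le R^\eps\|f\|_2 .
\end{equation}
\end{thm}

Unitarity gives both bounds with $R$ in place of $R^\eps$. The classical threshold corresponds to $R^{1/2}$ in the second.

The proof starts from the fact that a thin set is nearly extremal for the uncertainty principle wherever $U_r$ is not negligible on it. That part of the set lies in translates of approximate groups. We show that on a thin approximate group the phase $\tau|x|^2$ oscillates strongly for all $\tau$ outside a small set. This makes different $U_r$ almost orthogonal.

Several ingredients are borrowed. Additive energy was used to prove fractal uncertainty principles by Dyatlov and Zahl \cite{DyZ}. Generating a ring from scalars that nearly preserve a set is an idea of Katz and Tao \cite{KT} and Bourgain \cite{Bou}. Our clustering of the groups is the standard ball growing argument, as in \cite{AP}, and the orthogonality argument is of Cotlar--Stein type. We know of no precedent for the use of Strassen's algorithm in Section \ref{decay}. It serves to find a box of large dimension with a substantial part inside an approximate group.

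\medskip
\noindent\textbf{Plan of the article.} Section \ref{prelim} states the results we quote. Section \ref{decay} proves decay bounds on approximate groups. Section \ref{decomp} decomposes a thin set and proves Theorem \ref{main}. Section \ref{final} deduces Theorems \ref{distances} and \ref{operators}.

\medskip
\noindent\textbf{Notation.} Lebesgue measure is $|\cdot|$. We write $\lambda A$ for a dilate of $A$ and $A^{[k]}$ for its $k$-fold sumset. The relation $A\prec_cA'$ means that $A$ is covered by at most $R^c$ translates of $A'$.

The following convention is essential. Constants in exponents, denoted $C,C_0,L,O(\cdot)$ and so on, \emph{never depend on $d$}. Multiplicative constants, including those in $\lesssim$, may depend on $d$ and on all fixed parameters. They are absorbed by taking $R$ large after these parameters have been chosen.

\section{Preliminary facts}\label{prelim}

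\subsection{Relevant facts about sumsets}

All sets in this subsection are bounded and either open or cubical. We use Ruzsa's covering lemma and triangle inequality \cite[Chapter 2]{TV}, whose proofs apply to Lebesgue measure:
\begin{gather}
A\text{ is covered by at most }|A+S|/|S|\text{ translates of }S-S,\label{cover}\\
|A-A''|\,|A'|\le|A-A'|\,|A'-A''|.\label{triangle}
\end{gather}
If $G$ and $G'$ are symmetric and $Z=(x+G)\cap(x'+G')$, then
\begin{equation}\label{overlap}
|Z|\,|G+G'|\le|G^{[3]}|\,|G'^{[3]}|.
\end{equation}
Indeed, fix $z_0\in Z$. Any $b+b'\in G+G'$ equals $(b+z-z_0)+(b'-z+z_0)$ for every $z\in Z$. Hence $1_{G^{[3]}}*1_{G'^{[3]}}\ge|Z|$ on $G+G'$, and we integrate.

The next statement is the Balog--Szemer\'edi--Gowers theorem followed by the Pl\"unnecke--Ruzsa inequality \cite[Chapters 2 and 6]{TV}, applied to the centers of the cubes. Passing between centers and cubes costs a factor depending only on $d$, which is absorbed by $K$.

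\begin{thm}\label{bsg}
There is an absolute constant $c$ with the following property. If $A$ is cubical, $K\ge K_0(d)$ and $\|1_A*1_{-A}\|_2^2\ge K^{-1}|A|^3$, then some union $A'$ of cubes of $A$ satisfies
$$|A'|\ge K^{-c}|A|,\qquad|A'^{[3]}-A'^{[2]}|\le K^c|A'|.$$
\end{thm}

\subsection{The sum-product theorem}

We use the following form of \cite[Theorem 7]{Bou}; see also \cite{OSS}.

\begin{thm}[Bourgain]\label{bourgain}
For all $\kappa>0$ and $K\ge1$ there are $k\in\mathbb N$ and $\sigma,\xi_0>0$ with the following property. If $\theta$ is a probability measure on $[1/2,1]$ with $\theta(J)\le K|J|^\kappa$ for every interval $J$, then
$$\Big|\int e(\xi\lambda_1\cdots\lambda_k)\,d\theta(\lambda_1)\cdots d\theta(\lambda_k)\Big|\le|\xi|^{-\sigma}\qquad\text{for }|\xi|\ge\xi_0.$$
\end{thm}

\begin{cor}\label{ring}
Let $\theta$ be as above and let $\theta(\Lambda)=1$. There is $N=N(\kappa,K)$ such that the numbers obtained from $\Lambda$ by at most $N$ additions, subtractions and multiplications are dense in $[-1,1]$.
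\end{cor}

\begin{proof}
Let $p_j,p_j'$ be independent products of $k$ independent samples from $\theta$, and let $l=\lceil3/(2\sigma)\rceil$. The law of $\sum_{j\le l}(p_j-p_j')$ has a nonnegative Fourier transform, bounded by $|\xi|^{-3}$ for $|\xi|\ge\xi_0$. Its density is therefore Lipschitz, with constant depending only on $\xi_0$, and is largest at $0$. Since it is supported in $[-l,l]$, its value at $0$ is at least $1/(2l)$. So it is positive on $[-c,c]$ for some $c=c(\kappa,K)>0$. Now add $\lceil1/c\rceil$ such sums.
\end{proof}

\subsection{Fast matrix multiplication}

Strassen \cite{Str} multiplies two $2\times2$ block matrices using seven block products. Each factor in these products is a signed sum of at most two blocks. Iteration gives the following statement, in which $Z$ may have vector entries because the algorithm is bilinear.

\begin{thm}[Strassen]\label{strassen}
Let $m=2^n$ and let $M$ be a real $m\times m$ matrix. For an $m\times m$ array $Z$ of vectors, the array $MZ$ can be computed by a fixed sequence of $O(7^n)$ operations. Each operation adds or subtracts two vectors, or multiplies a vector by a signed sum of at most $m$ entries of $M$.
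\end{thm}

\section{Decay bounds on approximate groups}\label{decay}

A \emph{$C$-group} is a symmetric, open, $C$-thin set $G\subset B(0,4)$ with
$$|G|\ge R^{-C-d/2}\qquad\text{and}\qquad G+G\prec_CG.$$
Fix such a set, and let $\gamma,\gamma',\dots$ be independent and uniformly distributed in $G$. Then
\begin{equation}\label{frost}
\PP(\gamma\in B(x,\rho))\le R^{2C}\rho^{d/2}.
\end{equation}
For independent random vectors $X,Y$, define the bias
$$\beta(X,Y)=\sup_{|u|,|v|\le1}\big|\EE\,u(X)v(Y)e(X\cdot Y)\big|.$$
It is unchanged by translating $X$ or $Y$. It is also unchanged if $u$ and $v$ may depend on additional randomness, provided $(X,u)$ and $(Y,v)$ stay independent. Put $\beta(\tau)=\beta(\gamma,\tau\gamma')$. This is an even continuous function of $\tau$.

\begin{prop}\label{weyl}
For all $0<\eps<1$ and $C,L\ge1$ there is $d_0$ such that, for $d\ge d_0$ and large $R$, every $C$-group satisfies
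$$\big|\{\tau\in[0,2R]:\beta(\tau)\ge R^{-L}\}\big|\le R^\eps.$$
\end{prop}

We first show that a large value of $\beta(T)$ makes $G$ essentially its own dual at resolution $1/T$. For $T\ge1$ put $G_T=G+B(0,1/T)$. Note that $G_T+G_T\prec_{C+1}G_T$.

\begin{lem}\label{dual}
Suppose that $T\ge1$ and $\beta(T)\ge R^{-L}$.
\begin{enumerate}
\item[(i)] Let $X,Y$ be independent, and suppose that they lie in translates of $G_T$ with probabilities at least $p$ and $p'$. Then $\beta(X,TY)\gtrsim pp'R^{-2C-L}$.
\item[(ii)] If $|\lambda|\le1$ and $\beta(\lambda T)\ge R^{-L}$, then $\lambda G_T\prec_{O(C+L)}G_T$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Conditioning on the two events costs the factor $pp'$. After translating we may therefore write $X=X_0+\xi/T$ and $Y=Y_0+\zeta/T$, with $X_0,Y_0\in G$ and $|\xi|,|\zeta|\le1$. Then
$$e(TX_0\cdot Y_0)=e(TX\cdot Y)\,e(-\xi\cdot Y_0-X_0\cdot\zeta-\xi\cdot\zeta/T).$$
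Expand the last factor in a power series. This writes it as a sum of products of a function of $(X_0,\xi)$ and a function of $(Y_0,\zeta)$, with total supremum norm $\lesssim1$. Hence $\beta(X_0,TY_0)\lesssim\beta(X,TY)$.

For any $Z$ independent of $\gamma$ and $X_0$,
$$\EE\,u(\gamma)v(Z)e(\gamma\cdot Z)=\frac1{|G|}\int_{G+G}\EE\,(1_Gu)(w+X_0)\,v(Z)e(w\cdot Z)\,e(X_0\cdot Z)\,dw.$$
So $\beta(\gamma,Z)\le R^C\beta(X_0,Z)$. Using this in both variables gives $\beta(T)\le R^{2C}\beta(X_0,TY_0)$, which proves (i).

(ii) There are $v_1,v_2$ bounded by $1$ such that the functions
$$F_1(x)=\EE\,v_1(\gamma')e(\lambda Tx\cdot\gamma'),\qquad F_2(x)=\EE\,v_2(\gamma'')e(Tx\cdot\gamma'')$$
satisfy $\EE|F_j(\gamma)|\ge R^{-L}/2$. Averaging over $w\in G+G$, we find $w$ with
\begin{equation}\label{product}
\EE|F_1(\gamma)F_2(\gamma+w)|\gtrsim R^{-2L-C}.
\end{equation}
The function $F(x)=F_1(x)F_2(x+w)$ is the inverse Fourier transform of a complex measure $\nu$. This measure is supported in $B(0,8T)$, and $|\nu|$ is dominated by the law of $T(\lambda\gamma'+\gamma'')$. Put $p=\sup_y\PP(\lambda\gamma'\in y+G_T)$. Conditioning on $\gamma'$ and using \eqref{frost},
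$$\sup_y|\nu|(B(y,1))\le p\,R^{2C}T^{-d/2}.$$

Choose a Schwartz function $\chi$ with $|\chi|\ge1$ on $B(0,4)$ and with $\hat\chi$ supported in $B(0,1)$. The spectrum of $\chi F$ lies in $B(0,9T)$. So $|\chi F|^2$ is dominated by its own average against a rapidly decaying kernel at scale $1/T$. By \eqref{frost} and Plancherel's theorem,
$$\EE|F(\gamma)|^2\lesssim R^{2C}T^{d/2}\|\hat\chi*\nu\|_2^2\lesssim R^{2C}T^{d/2}\sup_y|\nu|(B(y,1))\le R^{4C}p.$$
Comparison with \eqref{product} gives $p\gtrsim R^{-4L-6C}$.

Thus for some $y$ the set $S=\{b\in G:\lambda b\in y+G_T\}$ has $|S|\gtrsim R^{-4L-6C}|G|$. By \eqref{cover}, $G\prec_{O(C+L)}S-S$. Since $\lambda(S-S)\subset G_T+G_T$, we get $\lambda G\prec_{O(C+L)}G_T$. The same then holds for $\lambda G_T\subset\lambda G+B(0,1/T)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{weyl}]
Suppose that the compact set $\mathcal T=\{\tau\in[0,2R]:\beta(\tau)\ge R^{-L}\}$ has measure greater than $R^\eps$.

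\smallskip\noindent\textbf{Step 1: differences.}
Let $T_0=\max\mathcal T$ and let $\tau,\tau'\in\mathcal T$. By Lemma \ref{dual}(ii), both $(\tau/T_0)G$ and $(\tau'/T_0)G$ are covered by $R^{O(C+L)}$ translates of $G_{T_0}$. Hence so is $((\tau-\tau')/T_0)G$. Lemma \ref{dual}(i) now gives
\begin{equation}\label{differences}
\beta(\tau-\tau')\ge R^{-L_1}\qquad(\tau,\tau'\in\mathcal T),
\end{equation}
where $L_1=O(C+L)$.

\smallskip\noindent\textbf{Step 2: all scalars nearly preserve $G$.}
Put $\kappa=\eps/2$, and choose an interval $I=[t,t+T]$ that maximizes $|\mathcal T\cap I|/|I|^\kappa$. Both endpoints of $I$ belong to $\mathcal T$, since otherwise we could shrink it. Comparison with $[0,2R]$ shows that
\begin{equation}\label{Tlarge}
T\ge\tfrac12R^{\eps/2}.
\end{equation}
Let $\Lambda=T^{-1}(\mathcal T\cap I-t)\subset[0,1]$, with its normalized Lebesgue measure $\theta$. By maximality, $\theta(J)\le|J|^\kappa$ for every interval $J$. In particular $\theta([1/2,1])\ge1-2^{-\kappa}$. So Corollary \ref{ring} applies to the normalized restriction of $\theta$ to $[1/2,1]$, with parameters depending only on $\eps$.

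By \eqref{differences}, we have $\beta(T)\ge R^{-L_1}$ and $\beta(\lambda T)\ge R^{-L_1}$ for $\lambda\in\Lambda$. Lemma \ref{dual}(ii) gives $\lambda G_T\prec_{O(L_1)}G_T$ for these $\lambda$. If $\lambda G_T\prec_cG_T$ and $\lambda'G_T\prec_{c'}G_T$, then
$$\lambda\lambda'G_T\prec_{c+c'}G_T,\qquad(\lambda\pm\lambda')G_T\prec_{c+c'+C+1}G_T.$$
Changing $\lambda$ by at most $1/T$ increases the exponent by at most $C+2$. Corollary \ref{ring} therefore yields $C_1=C_1(\eps,C,L)\ge C+1$ such that
\begin{equation}\label{allscalars}
\lambda G_T\prec_{C_1}G_T\qquad\text{for all }\lambda\in[-1,1].
\end{equation}

\smallskip\noindent\textbf{Step 3: matrices nearly preserve $G$.}
Let $m=2^n$, with $n$ to be chosen, and let $M$ be an $m\times m$ matrix with entries in $[0,1/m]$. Compute $MZ$ as in Theorem \ref{strassen}, for an array $Z$ with entries in $G$. All scalars that occur lie in $[-1,1]$.

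Suppose we have specified a translate of $G_T$ containing each input of an operation. By \eqref{allscalars}, its output then lies in one of $R^{C_1}$ specified translates of $G_T$. Consequently the possible arrays $MZ$ are covered by $R^{C_27^n}$ translates of $G_T^{m\times m}$, where $C_2=O(C_1)$ does not depend on $n$.

Let $Z,Z'$ have independent entries, uniform in $G$. By Cauchy--Schwarz, all entries of $M(Z-Z')$ lie in $G_T+G_T$ with probability at least $R^{-C_27^n}$. The $m$ columns of $Z-Z'$ are independent copies of $w=(w_1,\dots,w_m)$, where $w_i=\gamma_i-\gamma_i'$. Taking $m$th roots gives
$$\PP\big(Mw\in(G_T+G_T)^m\big)\ge R^{-C_2(7/2)^n}.$$
Now average over $M$, with independent entries uniform in $[0,1/m]$. For fixed $w$ the $m$ coordinates of $Mw$ are independent. Therefore
\begin{equation}\label{moment}
\EE_w\,q(w)^m\ge R^{-C_2(7/2)^n},\qquad
q(w)=\PP_\lambda\Big(\sum_{i=1}^m\lambda_iw_i\in G_T+G_T\Big),
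\end{equation}
where $\lambda$ is uniform in $[0,1/m]^m$.

\smallskip\noindent\textbf{Step 4: the contradiction.}
Since $7/4<2$, we can fix $n$, depending only on $\eps,C,L$, such that
\begin{equation}\label{choosen}
\frac{\eps\,2^n}8>2C_2(7/4)^n+4C+2+L_1.
\end{equation}
Put $\rho=T^{-1/4}$. Call $w$ degenerate if some $w_i$ lies within $\rho$ of the span of its predecessors. The part of $B(0,4)$ within $\rho$ of an affine plane of dimension less than $m$ is covered by $\lesssim\rho^{-m}$ balls of radius $\rho$. By \eqref{frost}, $w$ is degenerate with probability $\lesssim R^{2C}\rho^{d/2-m}$.

In view of \eqref{Tlarge}, we can choose $d_0$ so that for $d\ge d_0$ this probability is less than half the lower bound in \eqref{moment}. Then there is a nondegenerate $w$ with $q(w)\ge\frac12R^{-C_2(7/4)^n}$.

Fix this $w$, and let $X=\sum\lambda_iw_i$ and $Y=\sum\lambda_i'w_i$ be independent copies. Each lies in some translate of $G_T$ with probability at least $R^{-C-1}q(w)$. Lemma \ref{dual}(i) gives
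$$\beta(X,TY)\gtrsim R^{-2C_2(7/4)^n-4C-2-L_1}.$$
On the other hand, $X\cdot Y=\lambda\cdot\Gamma\lambda'$, where $\Gamma$ is the Gram matrix of $w$. Nondegeneracy gives $\det\Gamma\ge\rho^{2m}$. This is where we use that the Euclidean form is positive definite. Plancherel's theorem in $\R^m$ yields
$$\beta(X,TY)\lesssim(T^m\det\Gamma)^{-1/2}\le T^{-m/4}\lesssim R^{-\eps2^n/8}.$$
For large $R$ the two estimates contradict \eqref{choosen}.
\end{proof}

\section{Decomposition of a thin set and proof of Theorem \ref{main}}\label{decomp}

In this section all integrals in $r$ are over $[R,2R]$.

\begin{prop}\label{key}
For all $0<\eps<1$ and $C\ge1$ there are $C'\ge C$ and $d_0$ such that the following holds for $d\ge d_0$ and large $R$. Every cubical $C$-thin set $E\subset B(0,2)$ is contained in a set $E^+$ with $|E^+|\le R^{C'-d/2}$ such that
\begin{equation}\label{keybound}
\Big\|\int U_rg_r\,dr\Big\|_{L^2(E)}^2\le R^\eps\int\|U_rg_r\|_{L^2(E^+)}^2\,dr+R^{-2}\int\|g_r\|_2^2\,dr
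\end{equation}
whenever the functions $g_r$ are supported in a set $S$ with $|S|\le R^{C-d/2}$.
\end{prop}

\begin{proof}
Put $\eta=\eps/3$.

\smallskip\noindent\textbf{Step 1: extracting groups.}
Let $A$ be a union of cubes of $E$. Suppose that $\|1_AU_r1_S\|>R^{-2}$ for some $r\in[R,2R]$ and some $S$ with $|S|\le R^{C-d/2}$. Put $S'=2rS$, so that $|S'|\lesssim R^{C+d/2}$. The operator $V=1_A\mathcal F1_{S'}$, where $\mathcal F$ is the Fourier transform, has the same norm as $1_AU_r1_S$. Hence
$$R^{-8}\le\|VV^*\|_{HS}^2=\int(1_A*1_{-A})\,|\widehat{1_{S'}}|^2\le\|1_A*1_{-A}\|_2\,|S'|^{3/2}.$$
Thus $\|1_A*1_{-A}\|_2^2\gtrsim R^{-16-3C-3d/2}$. The left side is at most $|A|^3$, and $|A|\le R^{C-d/2}$. So Theorem \ref{bsg} gives a union $A'$ of cubes of $A$ with
$$|A'|\ge R^{-O(C)-d/2},\qquad|A'^{[3]}-A'^{[2]}|\le R^{O(C)}|A'|.$$

The set $G=A'-A'$ is an $O(C)$-group. Indeed, it is open and symmetric, and \eqref{cover} gives $G+G\prec_{O(C)}G$. Thinness follows from that of $E$ and the inequality
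$$|G\cap B(x,\rho)|\,|A'|=\int1_{G\cap B(x,\rho)}*1_{A'}\le|G+A'|\,\sup_y|A'\cap B(y,\rho)|.$$

Starting with $A=E$, remove such sets $A'$ for as long as possible. We obtain a partition $E=E_0\cup E_1\cup\dots\cup E_J$ and an exponent $C_0=O(C)$, with $C_0\ge C$, such that:
\begin{itemize}
\item $J\le R^{C_0}$, and $G_j=E_j-E_j$ is a $C_0$-group for $1\le j\le J$;
\item $\|1_{E_0}U_r1_S\|\le R^{-2}$ for all admissible $r$ and $S$.
\end{itemize}
By Cauchy--Schwarz, $E_0$ contributes at most $R^{-3}\int\|g_r\|_2^2\,dr$ to the left side of \eqref{keybound}.

\smallskip\noindent\textbf{Step 2: clustering the groups.}
For $1\le i,j\le J$ set
$$D(i,j)=\log_R\big(R^{C_0+d/2}|G_i+G_j|\big).$$
This function is symmetric and nonnegative, and $D(j,j)\le3C_0$. It satisfies the triangle inequality by \eqref{triangle}.

Put $\rho_n=10\cdot21^nC_0$ and $\mathcal B_n(j)=\{k:D(j,k)\le\rho_n\}$. The \emph{level} of $j$ is the least $n\ge0$ such that
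$$\#\mathcal B_{n+1}(j)\le R^\eta\,\#\mathcal B_n(j).$$
Since $J\le R^{C_0}$, every level is at most $N=\lceil C_0/\eta\rceil$.

For each $n$, choose a maximal family of indices $i$ of level $n$ whose balls $\mathcal B_n(i)$ are disjoint. Call these indices \emph{centers}. Assign every $j$ of level $n$ to a center $i$ of the same level with $D(i,j)\le2\rho_n$.

A center $i$ of level $n$ has at most $R^\eta$ centers $i'$ of that level with $D(i,i')\le10\rho_n$. Indeed, the balls $\mathcal B_n(i')$ of these centers are disjoint, and their union lies in $\mathcal B_{n+1}(i')$ for each of them. Apply the definition of level to the $i'$ with the smallest ball.

\smallskip\noindent\textbf{Step 3: weights with small overlap.}
For a center $i$ of level $n$, let $\mu_i$ be normalized Lebesgue measure on $G_i$, and define
$$Y_i=\bigcup_{j\text{ assigned to }i}\big(E_j+G_i^{[2]}\big),\qquad W_i=1_{Y_i}*\mu_i*\mu_i,\qquad Y_i^+=Y_i+G_i^{[2]}.$$
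Then $0\le W_i\le1_{Y_i^+}$, and $W_i=1$ on every $E_j$ assigned to $i$.

Each such $E_j$ lies in a translate of $G_j$. By \eqref{cover} it is covered by $R^{2\rho_n}$ translates of $G_i^{[2]}$. Since $G_i^{[6]}\prec_{5C_0}G_i$, it follows that
\begin{equation}\label{Ycover}
Y_i^+\prec_{2\rho_n+6C_0}G_i.
\end{equation}
Thus $E^+=E\cup\bigcup_iY_i^+$ has measure at most $R^{C'-d/2}$, with $C'=2\rho_N+9C_0$.

By \eqref{overlap}, a translate of $G_i$ and a translate of $G_{i'}$ intersect in measure at most $R^{7C_0-D(i,i')-d/2}$. If $i,i'$ have level $n$ and $D(i,i')>10\rho_n$, then \eqref{Ycover} gives
$$|Y_i^+\cap Y_{i'}^+|\le R^{19C_0-6\rho_n-d/2}.$$
Let $\mathcal O$ be the union of all these intersections, over all levels. Then $|\mathcal O|\le R^{-39C_0-d/2}$. By Step 2,
$$\sum_iW_i\le(N+1)R^\eta\,1_{E^+}+R^{C_0}1_{\mathcal O}.$$
If $g$ is supported in $S$, then $\|U_rg\|_\infty^2\lesssim R^d|S|\,\|g\|_2^2$. Therefore
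\begin{equation}\label{weights}
\sum_i\int W_i|U_rg|^2\lesssim R^\eta\|U_rg\|_{L^2(E^+)}^2+R^{-37}\|g\|_2^2.
\end{equation}

\smallskip\noindent\textbf{Step 4: almost orthogonality.}
Let $\beta_i$ be the function $\beta$ associated with $G_i$. For fixed $y$, the expression $\tau|y+b+b'|^2+\xi\cdot(y+b+b')$ is the sum of $2\tau b\cdot b'$, a function of $b$ and a function of $b'$. Hence
\begin{equation}\label{quadratic}
\sup_\xi\Big|\int W_i(x)\,e(\tau|x|^2+\xi\cdot x)\,dx\Big|\le|Y_i|\,\beta_i(2\tau).
\end{equation}
Apply Proposition \ref{weyl} with the parameters $\eta$, $C_0$ and $L=C'+2C_0+5$. None of these depends on $d$, so this fixes $d_0$. The symmetric set
$$\mathcal T_i=\{\tau\in[-R,R]:\beta_i(2\tau)\ge R^{-L}\}$$
has measure at most $R^\eta$. Expand
$$\int W_i\Big|\int U_rg_r\,dr\Big|^2=\iint\langle W_iU_rg_r,U_{r'}g_{r'}\rangle\,dr\,dr'.$$

If $r-r'\notin\mathcal T_i$, we write out the kernels and use \eqref{quadratic}. This gives
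$$|\langle W_iU_rg_r,U_{r'}g_{r'}\rangle|\lesssim R^d\,|Y_i|\,R^{-L}\|g_r\|_1\|g_{r'}\|_1\le R^{C+C'-L}\|g_r\|_2\|g_{r'}\|_2.$$
After integration and summation in $i$, these terms contribute $\lesssim R^{-4}\int\|g_r\|_2^2\,dr$.

For $r-r'\in\mathcal T_i$ we use $|zz'|\le(|z|^2+|z'|^2)/2$. These terms contribute at most
$$R^\eta\int\sum_i\int W_i|U_rg_r|^2\,dx\,dr,$$
which we estimate by \eqref{weights}. Since $1_{E\setminus E_0}\le\sum_iW_i$ and $2\eta<\eps$, we obtain \eqref{keybound} for large $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume $\eps<1$. Apply Proposition \ref{key} with the parameters $\eps/2$ and $C$, obtaining $C'$ and $E^+$. The set $E$ is also $C'$-thin, so we may apply the proposition a second time, with the parameters $\eps/2$ and $C'$ and with $S=E^+$. By unitarity, the second application gives
$$\Big\|\int U_rg_r\,dr\Big\|_{L^2(E)}^2\le2R^{\eps/2}\int\|g_r\|_2^2\,dr$$
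for all $g_r$ supported in $E^+$. Complex conjugation gives the same bound for $U_r^*$. By duality, for $f$ supported in $E$,
\begin{equation}\label{square}
\int\|U_rf\|_{L^2(E^+)}^2\,dr\le2R^{\eps/2}\|f\|_2^2.
\end{equation}
This contains the first bound in \eqref{mainbounds}.

For the second, use the first application of Proposition \ref{key} with $g_r=a(r)f$ and $S=E$. Together with \eqref{square}, it gives
$$\Big\|\int a(r)U_rf\,dr\Big\|_{L^2(E)}^2\le(2R^\eps+R^{-1})\|f\|_2^2\le R^{2\eps}\|f\|_2^2.\qedhere$$
\end{proof}

\section{Proof of the bounds for spherical averages and distance sets}\label{final}

Let $\mu$ be $s$-Frostman. In this section $\|\cdot\|_\mu$ and $\langle\cdot,\cdot\rangle_\mu$ are the norm and inner product of $L^2(\mu)$. Define
$$P_rf(x)=\int e(r|x-y|^2)f(y)\,d\mu(y).$$

\begin{prop}\label{pieces}
Let $0<\eps<1$, $d\ge d_0(\eps)$ and $d/2\le s\le d/2+1$. For all $R\ge1$,
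\begin{align}
\int_{R\le|r|\le2R}|\langle P_rf,g\rangle_\mu|\,dr&\lesssim R^{d/2-s+\eps}\|f\|_\mu\|g\|_\mu,\label{L1}\\
\Big(\int_{R\le|r|\le2R}\|P_rf\|_\mu^2\,dr\Big)^{1/2}&\lesssim R^{d/2-s+\eps}\|f\|_\mu.\label{L2}
\end{align}
\end{prop}

\begin{proof}
We may assume that $R$ is large, that $\|f\|_\mu=\|g\|_\mu=1$ and, by conjugation, that $r>0$. Put $\delta=R^{-1-\eps/d}$.

Choose a real $\phi\in C_c^\infty(B(0,1))$ with integral $1$ whose moments of orders $1,\dots,\lceil2d/\eps\rceil$ vanish. Put $\phi_\delta=\delta^{-d}\phi(\cdot/\delta)$, $F=(f\mu)*\phi_\delta$ and $H=(g\mu)*\phi_\delta$. On bounded sets the derivatives of order $k$ of $e(r|z|^2)$ are $\lesssim R^k$. Taylor's formula therefore gives
$$\big|\langle P_rf,g\rangle_\mu-(2r)^{-d/2}\langle U_rF,H\rangle\big|\lesssim R^{-2}.$$

For a cube $Q$ of the grid of mesh $\delta$, let $Q^*$ be the concentric cube of side $3\delta$. By Cauchy--Schwarz,
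\begin{equation}\label{local}
\int_Q|F|^2\lesssim\delta^{-d}\mu(Q^*)\int_{Q^*}|f|^2\,d\mu.
\end{equation}
The same holds for $H$ and $g$. In particular
\begin{equation}\label{global}
\|F\|_2+\|H\|_2\lesssim\delta^{(s-d)/2}\le R^{(d-s)/2+\eps/4}.
\end{equation}

Let $E\subset B(0,2)$ be the union of the cubes with $\mu(Q^*)\ge R^{d/2-5}|Q|$. For $\rho\ge\delta$ we have
$$|E\cap B(x,\rho)|\lesssim R^{5-d/2}\min(\rho^s,1).$$
For $\rho<\delta$ we have $|B(x,\rho)|\lesssim(\rho/R)^{d/2}$. Thus $E$ is $6$-thin.

By \eqref{local}, the parts of $F$ and $H$ outside $E$ have $L^2$ norm $\lesssim R^{d/4-5/2}$. Unitarity and \eqref{global} show that we may discard them:
\begin{equation}\label{reduction}
\big|\langle P_rf,g\rangle_\mu-(2r)^{-d/2}\langle U_r(1_EF),1_EH\rangle\big|\lesssim R^{-2}.
\end{equation}

Apply Theorem \ref{main} with the parameters $\eps/2$ and $C=6$. In its second estimate take $|a(r)|=(R/r)^{d/2}$, with the phase that makes $a(r)\langle U_r(1_EF),1_EH\rangle$ nonnegative. By \eqref{global} and \eqref{reduction},
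$$\int_R^{2R}|\langle P_rf,g\rangle_\mu|\,dr\lesssim R^{-d/2}R^{\eps/2}R^{d-s+\eps/2}+R^{-1}.$$
This proves \eqref{L1}. Taking the supremum over $g$ in \eqref{reduction}, for each $r$ separately, gives
$$\|P_rf\|_\mu\lesssim R^{-s/2+\eps/4}\|U_r(1_EF)\|_{L^2(E)}+R^{-2}.$$
Now \eqref{L2} follows from the first estimate of Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{operators}]
We may assume that $\eps<1/2$ and, by decreasing $s$, that $s\le d/2+1$. The range $|r|\le1$ is trivial in each of the integrals below.

(a) Consider the image of $f(y)\overline{g(x)}\,d\mu(y)\,d\mu(x)$ under $(x,y)\mapsto|x-y|^2$. Its inverse Fourier transform is $r\mapsto\langle P_rf,g\rangle_\mu$. Summing \eqref{L1} over dyadic $R$ shows that this function has $L^1$ norm $\lesssim\|f\|_\mu\|g\|_\mu$. So the image measure has a continuous density, supported in $[0,4]$ and bounded by a multiple of $\|f\|_\mu\|g\|_\mu$. The set $[t^2,(t+h)^2]\cap[0,4]$ has length $\lesssim h$. Hence $|\langle A_{t,h}f,g\rangle_\mu|\lesssim\|f\|_\mu\|g\|_\mu$.

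(b) By Cauchy--Schwarz and \eqref{L2},
\begin{equation}\label{pinned}
\Big\|\int_\R|P_rf|\,dr\Big\|_\mu\lesssim\sum_{R=1,2,4,\dots}R^{(d+1)/2-s+\eps}\|f\|_\mu\lesssim\|f\|_\mu.
\end{equation}
So, for $\mu$-almost every $x$, the image of $f\mu$ under $y\mapsto|x-y|^2$ has a continuous density bounded by $\int|P_rf(x)|\,dr$. A multiple of this quantity bounds $\sup_{t,h}|A_{t,h}f(x)|$.

(c) The image of $f\mu\times g\mu$ under $(y,z)\mapsto|x-y|^2+|x-z|^2$ has inverse Fourier transform $P_rf(x)P_rg(x)$. Therefore
$$\sup_{t,h}|\mathcal A_{t,h}(f,g)(x)|\lesssim\int_\R|P_rf(x)|\,|P_rg(x)|\,dr.$$
Integrate in $x$, and use Cauchy--Schwarz and \eqref{L2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{distances}]
Choose $s$ strictly between the stated threshold and $\dim_HE$. By Frostman's lemma, after a translation there is a nonzero $s$-Frostman measure $\mu$ whose support is a compact subset of $E$.

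In case (a), Theorem \ref{operators}(a) shows that the image of $\mu\times\mu$ under the squared distance has a nonzero continuous density. This density is positive on an interval. That interval lies in the compact set $\{|x-y|^2:x,y\in\operatorname{supp}\mu\}$, so $\Delta(E)$ contains an interval.

In case (b), apply \eqref{pinned} with $f=1$. For $\mu$-almost every $x$, the image of $\mu$ under $y\mapsto|x-y|^2$ has a nonzero continuous density, and the same argument applies.
\end{proof}

\end{document}
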